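\documentclass[oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\hmu}{\widehat{\mu}}

\begin{document}

\title{On the Rajchman property for self-affine measures on $\R^{d}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which self-affine measures on $\R^{d}$ have a Fourier transform tending to $0$ at infinity. A self-affine measure which is not carried by a hyperplane fails to have this property if and only if it has a singular affine image of Pisot type. No structural assumption is made on the linear parts, and contraction on average suffices. For contracting systems we also characterize algebraically those which generate a non-Rajchman measure, and we describe the set of all probability vectors that give Rajchman measures by at most $d$ spectral radius equations.
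\end{abstract}

\maketitle

\section{Introduction and the main results}

\subsection{Introduction}

Let $d\ge1$. We write points $x\in\R^{d}$ as columns and frequencies $\xi$ as rows, and put $e(t):=e^{2\pi it}$. A Borel probability measure $\nu$ on $\R^{d}$ is called Rajchman if its Fourier transform
\[
\widehat{\nu}(\xi):=\int e(\xi x)\:d\nu(x)
\]
tends to $0$ as $|\xi|\to\infty$. We refer to \cite{Ly} for the history of this notion and to \cite{Sah} for its role in fractal geometry. This paper decides which self-affine measures are Rajchman.

An \emph{affine system} is a finite family $\Phi=\{\varphi_{i}(x)=A_{i}x+a_{i}\}_{i=1}^{\ell}$ with $A_{i}\in GL_{d}(\R)$ and $a_{i}\in\R^{d}$. It is a \emph{self-affine iterated function system} (IFS) if all of its maps are strict contractions for some norm. Let $\Delta$ be the set of probability vectors $p=(p_{i})_{i=1}^{\ell}$ with positive entries. For a word $w=i_{1}\dots i_{m}$ put $\varphi_{w}:=\varphi_{i_{1}}\circ\dots\circ\varphi_{i_{m}}$, and define $A_{w}$ and $p_{w}$ as the corresponding products. Let $\Delta_{-}$ be the set of $p\in\Delta$ for which the system contracts on average, meaning that
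\[
\lim_{m\to\infty}\frac{1}{m}\sum_{|w|=m}p_{w}\log\Vert A_{w}\Vert<0.
\]
For a self-affine IFS we have $\Delta_{-}=\Delta$. For each $p\in\Delta_{-}$ exactly one probability measure $\mu_{p}$ satisfies
\[
\mu_{p}=\sum_{i=1}^{\ell}p_{i}\cdot\varphi_{i}\mu_{p},
\]
where $\varphi_{i}\mu_{p}$ denotes the pushforward. We call it the self-affine measure of $\Phi$ and $p$.

The system is \emph{affinely irreducible} if no proper affine subspace is invariant under all of its maps. When this fails $\mu_{p}$ is carried by a hyperplane, and so it is not Rajchman. A noninvertible $A_{i}$ would similarly force $\mu_{p}$ to give positive mass to a hyperplane. Thus invertibility and affine irreducibility exclude only trivial cases.

The known obstructions to Fourier decay are arithmetic. Erd\H{o}s \cite{Er} and Salem \cite{Sa} showed that the Bernoulli convolution with parameter $\lambda$ is non-Rajchman exactly when $\lambda^{-1}$ is a Pisot number other than $2$. For orientation preserving systems on the line, Li and Sahlsten \cite{LS} proved the Rajchman property when the contraction ratios generate a noncyclic group. Br\'emont \cite{Br} treated the cyclic case (see also Varj\'u and Yu \cite{VY}). He showed that non-Rajchman measures come only from systems conjugate to $\{\theta^{-n_{i}}x+a_{i}\}$ with $\theta$ a Pisot number and $a_{i}\in\Q(\theta)$, and that for such systems the Rajchman property is equivalent to absolute continuity. These two results of his allow contraction on average.

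In higher dimensions Pisot numbers are replaced by the following notion.

\begin{defn}
A nonempty set $\{\theta_{1},\dots,\theta_{k}\}\subset\CC$ is a \emph{P.V. tuple} if it is the set of roots of modulus greater than $1$ of a monic integer polynomial which has no root of modulus $1$.
\end{defn}

Three classes of self-affine IFSs on $\R^{d}$ have been understood. The first consists of systems of similarities. Rapaport \cite{Ra} proved that an affinely irreducible system of this kind has a non-Rajchman measure $\mu_{p}$ if and only if its projection to some nonzero subspace, invariant under all the $A_{i}$, has two properties: the linear parts generate a finite-by-cyclic group, and the translations satisfy a rationality condition with respect to a P.V. tuple of eigenvalues. That theorem does not say which $p$ give non-Rajchman measures. This question is raised in both \cite{Br} and \cite{Ra}.

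The second class is that of Li and Sahlsten \cite{LS2}. They proved that $\mu_{p}$ is Rajchman when $d\ge2$, the attractor is not a point, and the $A_{i}$ generate a proximal and totally irreducible group.

The third class consists of homogeneous systems, in which $A_{1}=\dots=A_{\ell}$. Following work of Solomyak \cite{So}, these were recently settled by Feng and Yi \cite{FY}. They obtained an analogue of Rapaport's theorem and also decided the Rajchman property for each individual $p$.

Many systems belong to none of these classes. Examples are inhomogeneous diagonal or triangular systems, and systems whose linear parts are irreducible but neither proximal nor conformal. We treat all systems and all probability vectors by a single argument.

\subsection{The main results}

Call an integer $D\times D$ matrix $M$ \emph{hyperbolic} if $\det M\ne0$ and no eigenvalue of $M$ has modulus $1$. Then $\R^{D}=E^{u}\oplus E^{s}$, where $E^{u}$ and $E^{s}$ are the $M$-invariant subspaces corresponding to the eigenvalues outside and inside the unit circle. We write $y=y^{u}+y^{s}$ accordingly. Since $|\det M|\ge1$ we have $E^{u}\ne\{0\}$, whereas $E^{s}$ may be trivial. Let $G$ be the group of affine maps generated by $\Phi$.

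\begin{defn}\label{def:factor}
A \emph{P.V. factor} of $\Phi$ consists of a hyperbolic matrix $M$ and a surjective affine map $\pi:\R^{d}\to E^{u}$ with the following property. There is a subgroup $H$ of finite index in $G$ such that for each $g\in H$ there are $n(g)\in\Z$ and $b(g)\in\Q^{D}$ with
\begin{equation}\label{eq:factor}
\pi(gx)=M^{-n(g)}\pi(x)+b(g)^{u}\quad\text{for all }x\in\R^{d}.
\end{equation}
We refer to the factor simply as $\pi$.
\end{defn}

Our first theorem concerns individual measures. Densities and singularity refer to the Lebesgue measure of $E^{u}$.

\begin{thm}\label{thm:A}
Let $\Phi$ be an affinely irreducible affine system on $\R^{d}$ with $\Delta_{-}\ne\emptyset$. There are P.V. factors $\pi_{1},\dots,\pi_{r}$, with $0\le r\le d$, such that for every $p\in\Delta_{-}$ the following are equivalent.
\begin{enumerate}
\item $\mu_{p}$ is Rajchman.
\item For every P.V. factor $\pi$, the measure $\pi\mu_{p}$ has a bounded density.
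\item None of the measures $\pi_{1}\mu_{p},\dots,\pi_{r}\mu_{p}$ is singular.
\end{enumerate}
\end{thm}

The second theorem extends the characterization in \cite{Ra} to all self-affine IFSs and identifies the exceptional probability vectors. We write $\rho$ for the spectral radius.

\begin{thm}\label{thm:B}
Let $\Phi$ be an affinely irreducible self-affine IFS on $\R^{d}$. The following are equivalent.
\begin{enumerate}
\item $\mu_{p}$ is non-Rajchman for some $p\in\Delta$.
\item $\mu_{p}$ is non-Rajchman for all $p\in\Delta$ outside a semialgebraic set of dimension at most $\ell-2$.
\item $\Phi$ has a P.V. factor.
\item There are a P.V. tuple $\{\theta_{1},\dots,\theta_{k}\}$, nonconstant affine functions $f_{1},\dots,f_{k}:\R^{d}\to\CC$ and a subgroup $H$ of finite index in $G$, such that for each $g\in H$ there are $n\in\Z$ and $P\in\Q[X]$ with
\[
f_{j}\circ g=\theta_{j}^{-n}f_{j}+P(\theta_{j})\quad\text{for }1\le j\le k.
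\]
\end{enumerate}
Moreover, there are irreducible square matrices $\mathbf{T}_{1}(p),\dots,\mathbf{T}_{r}(p)$, with $0\le r\le d$, whose entries are linear forms in $p$ with nonnegative algebraic coefficients, such that for every $p\in\Delta$
\[
\mu_{p}\text{ is Rajchman}\quad\Longleftrightarrow\quad\rho(\mathbf{T}_{j}(p))=1\text{ for all }1\le j\le r.
\]
\end{thm}

Some comments on these statements follow.
\begin{itemize}
\item The matrix $\mathbf{T}_{j}(p)$ is constructed explicitly from $\pi_{j}$ in Section \ref{subsec:matrix}. For systems of similarities this answers the question from \cite{Br,Ra} mentioned above.
\item The passage to a subgroup of finite index is essential. In contrast with \cite{Ra,FY}, the obstruction need not be visible on a subspace invariant under all the $A_{i}$ (Example \ref{ex:index}).
\item The matrix $M$ need not be diagonalizable, and its characteristic polynomial may be reducible. For individual measures reducible polynomials cannot be avoided (Example \ref{ex:reducible}), and one factor may not be enough (Example \ref{ex:two}).
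\item For homogeneous systems \cite{FY} contains further information which we do not reprove: when the P.V. tuple has a conjugate inside the unit circle, there are no exceptional $p$ at all.
\item Theorem \ref{thm:B} is proved only for contracting systems. We do not consider rates of decay.
\end{itemize}

In most situations it is easy to see that there is no P.V. factor.

\begin{cor}\label{cor:main}
Let $\Phi$ be an affinely irreducible affine system and let $p\in\Delta_{-}$. Each of the following conditions implies that $\mu_{p}$ is Rajchman.
\begin{enumerate}
\item No subgroup of finite index in $\langle A_{1},\dots,A_{\ell}\rangle$ has a common left eigenvector in $\CC^{d}$. This holds whenever $d\ge3$ and the group is totally irreducible.
\item For some word $w$ with $\Vert A_{w}\Vert<1$, no eigenvalue of $A_{w}^{-1}$ belongs to a P.V. tuple.
\item The $A_{i}$ are upper triangular, and for each $1\le j\le d$ the numbers $|(A_{i})_{jj}|$, $1\le i\le\ell$, generate a noncyclic multiplicative group.
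\end{enumerate}
\end{cor}

Part (1) removes the proximality assumption from the Rajchman theorem of \cite{LS2} when $d\ge3$.

\begin{proof}
Suppose that $\mu_{p}$ is not Rajchman. By Theorem \ref{thm:A} there is a P.V. factor. Compose its linear part with a left eigenvector of $M|_{E^{u}}$, with eigenvalue $\theta$. This gives a nonzero complex row $\zeta$ with $\zeta A_{g}=\theta^{-n(g)}\zeta$ for $g\in H$, where $A_{g}$ is the linear part of $g$. So (1) fails. The real and imaginary parts of $\zeta$ span a subspace of dimension at most $2$ with a finite orbit, which explains the second sentence of (1).

If $\Vert A_{w}\Vert<1$, choose $m\ge1$ with $\varphi_{w}^{m}\in H$. Then $A_{w}^{-1}$ has an eigenvalue $\alpha$ with $\alpha^{m}=\theta^{n}$, and necessarily $n\ge1$. Thus $\alpha$ is an algebraic integer with $|\alpha|>1$ and with no conjugate of modulus $1$, so (2) fails.

Finally, in the triangular case let $j$ be the first index with $\zeta_{j}\ne0$. Then $|(A_{g})_{jj}|=|\theta|^{-n(g)}$ for $g\in H$. Since $H$ has finite index, (3) fails.
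\end{proof}

\subsection{Examples}

\begin{example}\label{ex:index}
Let $\varphi_{1}(x,y)=(x/3,y/9)$ and $\varphi_{2}(x,y)=(y/3+1,x/3)$. The linear parts have no common invariant line, and the group they generate contains a copy of $\Z^{2}$. The maps with diagonal linear part form a subgroup of index $2$ in $G$. With this subgroup $\pi(x,y)=x$ is a P.V. factor, with $M=(3)$. The support of $\pi\mu_{p}$ is covered by $2^{m}$ intervals of length $O(3^{-m})$ for every $m$. Hence $\mu_{p}$ is non-Rajchman for all $p\in\Delta$.
\end{example}

\begin{example}\label{ex:reducible}
Take the six maps $(x,y)\mapsto((x+i)/2,(y+j)/3)$ with $i\in\{0,1\}$ and $j\in\{0,1,2\}$. Let $p\in\Delta$ be nonuniform with uniform marginals. Both coordinate projections of $\mu_{p}$ equal Lebesgue measure on $[0,1]$. However, the identity is a P.V. factor with $M=\operatorname{diag}(2,3)$, and $\mu_{p}$ is singular. So $\mu_{p}$ is non-Rajchman.
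\end{example}

\begin{example}\label{ex:two}
Let $\tau=(\sqrt{5}-1)/2$, $\varphi_{1}(x,y)=(x/2,\tau y)$ and $\varphi_{2}(x,y)=((x+1)/2,\tau^{2}y+\tau)$. Both coordinates are P.V. factors. Every P.V. factor has the same fibres as one of them, since the linear parts generate $\Z^{2}$ and the axes are the only eigendirections of the powers of $A_{1}$. The first projection of $\mu_{p}$ is absolutely continuous only for $p=(1/2,1/2)$, and the second only for $p=(\tau,\tau^{2})$. Thus $\mu_{p}$ is never Rajchman, but no single factor detects this for all $p$.
\end{example}

\subsection{About the proof}

The arguments of \cite{LS,LS2,Ra} use renewal theorems for the random walk $\xi\mapsto\xi A_{i}$ on frequencies, and these depend on the structure of the linear group. We do not analyse this walk for a general $\xi$. Instead we assume that
\[
s:=\limsup_{|\xi|\to\infty}|\hmu(\xi)|>0,
\]
and study only the large frequencies at which $|\hmu|$ is close to $s$.

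Along the walk $|\hmu|$ is a submartingale, and at such a frequency it has no room to increase. It follows that the walk is likely to stay among these frequencies until its norm becomes bounded. It also follows that $\hmu(\xi+t)\approx\hmu(\xi)\hmu(t)$ for bounded $t$. Factorizations of this kind are familiar from the study of generalized characters of infinite convolutions (see Brown and Moran \cite{BM}). Here the factorization shows that the distance between two nearly extremal frequencies avoids a fixed interval. By moving all of them with one random word, we deduce that those of norm at most $R$ form only $O(\log R)$ clusters.

This count forces the matrices $A_{w}$, restricted to a suitable subspace, to have linear growth. An algebraic argument then yields a subspace on which a subgroup of finite index acts through a cyclic group, and on which $\hmu$ does not decay. This reduction is the main new step.

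In the cyclic case we follow the strategy of \cite{Sa,Br,VY,Ra,FY}. We prove that certain distances to the integers are square summable, and then apply Pisot's method \cite{Pi}. For the converse we use Br\'emont's idea \cite{Br} of comparing the measure with Haar measure on a torus. Matrix criteria for absolute continuity in Pisot and integral settings appear in \cite{LNR,FY}, and ours is of the same kind.

\subsection*{Organisation of the paper}

Section \ref{sec:prelim} collects facts on subgroups of finite index and on P.V. factors. Section \ref{sec:reduction} contains the reduction to the cyclic case. In Section \ref{sec:cyclic} we construct a P.V. factor from a non-Rajchman measure. Section \ref{sec:measures} studies the images of $\mu_{p}$ under P.V. factors. The two theorems are deduced in Section \ref{sec:proof}.

\section{Preliminaries}\label{sec:prelim}

\subsection{General notations}

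From now on $\Phi$ is an affinely irreducible affine system with $\Delta_{-}\ne\emptyset$. We write $|\cdot|$ for the Euclidean norm, $\Vert\cdot\Vert$ for the operator norm, and $\Vert t\Vert_{\Z}$ for the distance from $t\in\R$ to $\Z$. The letter $C$ denotes constants whose value may change. Fix $0<\kappa<1$ with
\[
\kappa|\xi|\le|\xi A_{i}|\le\kappa^{-1}|\xi|\quad\text{for all }\xi\text{ and }i.
\]
The group $G$ acts on frequencies on the right through the linear parts $A_{g}$, and
\[
\widehat{g\nu}(\xi)=e(\xi g(0))\,\widehat{\nu}(\xi A_{g}).
\]
For a subspace $\V$ of frequencies, $A|_{\V}$ is the map $\xi\mapsto\xi A$ on $\V$. The prefix of length $m$ of a word or sequence $w$ is denoted by $w|m$.

When $p\in\Delta_{-}$ is fixed we write $\mu=\mu_{p}$, and $\omega$ is a sequence of independent letters with law $p$. By the Furstenberg--Kesten theorem \cite{FK} there is $c>0$ such that almost surely
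\begin{equation}\label{eq:FK}
\Vert A_{\omega|m}\Vert\le e^{-cm}\quad\text{for all large }m.
\end{equation}
In particular $\Vert A_{v}\Vert<1$ for some word $v$. By taking powers, every subgroup of finite index in $G$ contains such a $\varphi_{v}$.

The limit $X:=\lim_{m}\varphi_{\omega|m}(x)$ exists almost surely, does not depend on $x$, and has law $\mu$. Given that $\omega$ begins with $w$, the law of $X$ is $\varphi_{w}\mu$. Hence, if no word of a set $\mathcal{W}$ is a proper prefix of another, then
\begin{equation}\label{eq:cut}
\mu\ge\sum_{w\in\mathcal{W}}p_{w}\cdot\varphi_{w}\mu,\quad\text{with equality if }\sum_{w\in\mathcal{W}}p_{w}=1.
\end{equation}
The affine span of $\operatorname{supp}\mu$ is invariant under $\Phi$, and so it equals $\R^{d}$.

\subsection{Subgroups of finite index}

\begin{lem}\label{lem:index}
Let $H$ have finite index in $G$. Then $H$ preserves no proper affine subspace, and $H$ is generated by finitely many maps of the form $\varphi_{w}$.
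\end{lem}

\begin{proof}
For the first claim we may assume that $H$ is normal. The fixed point of a contraction in $H$ lies in every $H$-invariant affine subspace. So there is a smallest such subspace. By normality it is $G$-invariant, and therefore it is $\R^{d}$.

Each $\varphi_{i}$ acts on the finite set $H\backslash G$ as a permutation of finite order. So for each coset $q$ there are words $v_{q},v_{q}'$ with $H\varphi_{v_{q}}=q$ and $q\varphi_{v_{q}'}=H$, and we take $v_{H}$ to be empty. By Schreier's lemma $H$ is generated by the elements
\[
\varphi_{v_{q}}\varphi_{i}\varphi_{v_{q'}}^{-1}=\varphi_{v_{q}iv_{q'}'}\,(\varphi_{v_{q'}v_{q'}'})^{-1},\qquad q'=q\varphi_{i}.
\]
Both factors on the right belong to $H$.
\end{proof}

\begin{lem}\label{lem:ladder}
Let $p\in\Delta_{-}$, let $H$ have finite index in $G$, and let $n:H\to\Z$ be a surjective homomorphism. Suppose that there are $\Theta>1$ and a nonzero $H$-invariant subspace $\V$ of frequencies with $|\det(A_{g}|_{\V})|=\Theta^{-n(g)}$ for $g\in H$. Write $n_{w}:=n(\varphi_{w})$ when $\varphi_{w}\in H$. Let $\mathcal{R}$ be the set of words $w$ which satisfy $\varphi_{w}\in H$ and $n_{w}\ge1$, and have no proper prefix with these two properties. Then
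\begin{enumerate}
\item $\sum_{w\in\mathcal{R}}p_{w}=1$, $\sum_{w\in\mathcal{R}}p_{w}|w|<\infty$ and $\lambda:=\sum_{w\in\mathcal{R}}p_{w}n_{w}<\infty$;
\item $\{\varphi_{w}\}_{w\in\mathcal{R}}$ generates $H$.
\end{enumerate}
\end{lem}

\begin{proof}
The cosets $H\varphi_{\omega|m}$ form a finite irreducible Markov chain. Its return times $t_{1}<t_{2}<\dots$ to $H$ cut $\omega$ into i.i.d. words of finite mean length. Thus $S_{j}:=n_{\omega|t_{j}}$ is a random walk on $\Z$. The assumption on determinants gives $|n_{w}|\le C|w|$, and together with (\ref{eq:FK}) it gives $\liminf S_{j}/j>0$ almost surely. So the steps have a finite positive mean. For such a walk the first $j$ with $S_{j}\ge1$ has finite expectation \cite[Section XII.2]{Fe}. Now (1) follows from Wald's identity.

Fix $v\in\mathcal{R}$ and let $\varphi_{w}\in H$. For large $k$, the value of $n$ at $wv^{k}$ exceeds its value at each proper prefix whose map lies in $H$. A nonempty word with this property has a prefix in $\mathcal{R}$, and what remains is empty or has the same property. So $wv^{k}$ is a concatenation of words from $\mathcal{R}$. Hence $\varphi_{w}$ lies in the group generated by $\{\varphi_{w'}\}_{w'\in\mathcal{R}}$, and (2) follows from Lemma \ref{lem:index}.
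\end{proof}

In the setting of this lemma, $\omega$ is almost surely a concatenation $I_{1}I_{2}\dots$ of i.i.d. words from $\mathcal{R}$. Put $W_{j}:=I_{1}\dots I_{j}$. By (2), the integers $\{n_{w}\}_{w\in\mathcal{R}}$ have greatest common divisor $1$. So the discrete renewal theorem \cite{EFP} gives
\begin{equation}\label{eq:renewal}
U_{N}:=\PP\{n_{W_{j}}=N\text{ for some }j\ge0\}\longrightarrow\lambda^{-1}\quad\text{as }N\to\infty.
\end{equation}

\subsection{Basic properties of P.V. factors}

Let $M$ be hyperbolic. A sequence of nonzero rational vectors with bounded denominators cannot tend to $0$. Applying this to $M^{k}b$ and to $\zeta M^{k}$ shows that
\begin{equation}\label{eq:inj}
b^{u}\ne0\ \text{ and }\ \zeta|_{E^{u}}\ne0\quad\text{for all nonzero rational columns }b\text{ and rows }\zeta.
\end{equation}
For an affine map $\pi$ on $\R^{d}$, let $\V_{\pi}$ be the space of frequencies which are constant on the fibres of $\pi$. When $\pi$ is surjective, $\pi\mu$ is Rajchman if and only if $\hmu$ tends to $0$ at infinity along $\V_{\pi}$.

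The next lemma shows that surjectivity in Definition \ref{def:factor} is only a normalization.

\begin{lem}\label{lem:onto}
Let $\pi:\R^{d}\to E^{u}$ be a nonconstant affine map which satisfies (\ref{eq:factor}) on a subgroup $H$ of finite index. Then $n:H\to\Z$ is a well defined homomorphism, and $n(g)>0$ when $\Vert A_{g}\Vert<1$. There is a P.V. factor $\pi'$ with $\V_{\pi'}=\V_{\pi}$, whose homomorphism is a positive multiple of $n$.
\end{lem}

\begin{proof}
The linear part $\pi_{0}\ne0$ of $\pi$ satisfies $\pi_{0}A_{g}=M^{-n(g)}\pi_{0}$. Since $M$ expands $E^{u}$, the claims about $n$ follow. After replacing $M$ by a positive power we may assume that $n$ is surjective.

Let $x_{0}$ be the fixed point of a contraction $h\in H$. Then $\pi(x_{0})=b_{0}^{u}$, where $b_{0}=(I-M^{-n(h)})^{-1}b(h)$ is rational. Subtracting $b_{0}^{u}$ from $\pi$ preserves the form of (\ref{eq:factor}), so we may assume that $\pi(x_{0})=0$. Now $\W:=\pi(\R^{d})$ is an $M$-invariant linear subspace. By Lemma \ref{lem:index} it is spanned by the vectors $\pi(gx_{0})=b(g)^{u}$, $g\in H$.

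Let $F$ be the real span of $\{b\in\Q^{D}:b^{u}\in\W\}$. This is an $M$-invariant rational subspace which contains every $b(g)$, and its expanding part is $\W$. In a basis of the lattice $F\cap\Z^{D}$ the map $M|_{F}$ is a hyperbolic matrix. With this matrix $\pi$ is a P.V. factor.
\end{proof}

\begin{lem}\label{lem:finite}
There are P.V. factors $\pi_{1},\dots,\pi_{r}$, with $0\le r\le d$, such that for every P.V. factor $\pi$ we have $\V_{\pi}\subset\V_{\pi_{j}}$ for some $j$.
\end{lem}

\begin{proof}
Call two factors $\pi,\pi'$ equivalent if their homomorphisms satisfy $an=a'n'$ on a subgroup of finite index, for some coprime positive integers $a,a'$. In that case $n=a'n''$ and $n'=an''$ there, with $n''$ integer valued. So the map $(\pi,\pi')$ satisfies (\ref{eq:factor}) with the matrix $M^{a'}\oplus(M')^{a}$. By Lemma \ref{lem:onto}, $\V_{\pi}+\V_{\pi'}=\V_{\pi''}$ for a factor $\pi''$ in the same class. Hence each class contains a factor whose space contains those of all the others.

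It remains to bound the number of classes. Let $\pi_{1},\dots,\pi_{r}$ be pairwise inequivalent, and let $H$ be a subgroup of finite index which serves for all of them. The complexification of $\V_{\pi_{j}}$ contains some $\zeta_{j}\ne0$ with $\zeta_{j}A_{g}=\theta_{j}^{-n_{j}(g)}\zeta_{j}$ for $g\in H$, where $|\theta_{j}|>1$. By inequivalence these $r$ characters of $H$ have distinct absolute values. So the $\zeta_{j}$ are linearly independent, and $r\le d$.
\end{proof}

\begin{lem}\label{lem:tuple}
Conditions (3) and (4) of Theorem \ref{thm:B} are equivalent.
\end{lem}

\begin{proof}
Let $\pi$ be a P.V. factor. Take an eigenvalue $\theta_{1}$ of $M$ with $|\theta_{1}|>1$, and let $\theta_{1},\dots,\theta_{k}$ be its conjugates outside the unit circle. They form a P.V. tuple. There is a row $\zeta\in\Q[X]^{D}$ such that $\zeta(\theta_{1})$ is a left eigenvector of $M$ for $\theta_{1}$. By conjugation, $\zeta(\theta_{j})$ is a left eigenvector for $\theta_{j}$. It vanishes on $E^{s}$, and hence not on $E^{u}$. So (4) holds with $f_{j}=\zeta(\theta_{j})\pi$ and $P=\zeta\,b(g)$.

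Conversely, assume (4). After discarding some indices we may assume that $\theta_{1},\dots,\theta_{k}$ are exactly the conjugates of $\theta_{1}$ outside the unit circle. If $\theta_{j}$ is real then the zero set of $\operatorname{Im}f_{j}$ is $H$-invariant. By Lemma \ref{lem:index} the function $\operatorname{Im}f_{j}$ is then constant, and we replace $f_{j}$ by $\operatorname{Re}f_{j}$.

Let $M$ be the matrix of multiplication by $\theta_{1}$ on $\Z[\theta_{1}]\cong\Z^{D}$, which is hyperbolic. Identify $\R^{D}$ with the real polynomials of degree less than $D$. Evaluation at those $\theta_{j}$ with $\operatorname{Im}\theta_{j}\ge0$ vanishes on $E^{s}$, and it identifies $E^{u}$ with a product of copies of $\R$ and $\CC$. Under this identification the map $(f_{j})_{\operatorname{Im}\theta_{j}\ge0}$ satisfies (\ref{eq:factor}). Now apply Lemma \ref{lem:onto}.
\end{proof}

\section{Reduction to the cyclic case}\label{sec:reduction}

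In this section and the next, $p\in\Delta_{-}$ is fixed and $\mu=\mu_{p}$ is assumed to be non-Rajchman. Set
\[
s(R):=\sup_{|\xi|\ge R}|\hmu(\xi)|,\qquad s:=\lim_{R\to\infty}s(R)>0.
\]
A sequence of frequencies $(\xi_{j})$ is called \emph{extremal} if $|\xi_{j}|\to\infty$ and $|\hmu(\xi_{j})|\to s$. Equivalently, it eventually lies in each of the sets
\[
\Xi(\epsilon):=\{\xi\::\:|\xi|\ge\epsilon^{-1}\text{ and }|\hmu(\xi)|\ge s-\epsilon\},\qquad\epsilon>0.
\]
Our goal is the following statement.

\begin{prop}\label{prop:cyclic}
There are a subgroup $H$ of finite index in $G$, an $H$-invariant subspace $\V$ of frequencies, and a word $v$ with $\varphi_{v}\in H$ and $\Vert A_{v}\Vert<1$, such that
\begin{enumerate}
\item the group $\{A_{g}|_{\V}\}_{g\in H}$ is generated by $T:=A_{v}|_{\V}$;
\item $\V$ contains an extremal sequence.
\end{enumerate}
\end{prop}

\subsection{Extremal frequencies}

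For each frequency $\xi$ consider the bounded martingale
\[
Y_{m}^{\xi}:=\EE\left[e(\xi X)\:\big|\:\omega|m\right]=\widehat{\varphi_{\omega|m}\mu}(\xi).
\]
It satisfies $Y_{0}^{\xi}=\hmu(\xi)$ and $|Y_{m}^{\xi}|=|\hmu(\xi A_{\omega|m})|$. So for every almost surely finite stopping time $\tau$,
\begin{equation}\label{eq:var}
\EE\,|Y_{\tau}^{\xi}-\hmu(\xi)|^{2}=\EE\,|\hmu(\xi A_{\omega|\tau})|^{2}-|\hmu(\xi)|^{2}.
\end{equation}
For $|\xi|\ge R$ let $\tau_{R}^{\xi}$ be the first $m$ with $|\xi A_{\omega|m}|<R$. It is almost surely finite, and $|\xi A_{\omega|m}|\ge\kappa R$ for all $m\le\tau_{R}^{\xi}$.

\begin{lem}\label{lem:extremal}
Let $(\xi_{j})$ be extremal.
\begin{enumerate}
\item For every word $w$ the sequence $(\xi_{j}A_{w})$ is extremal.
\item If $t_{j}\to t$ then $|\hmu(\xi_{j}+t_{j})|\to s\,|\hmu(t)|$.
\end{enumerate}
In addition, for every $R>0$,
\begin{equation}\label{eq:shell}
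\sup\{|\hmu(\xi)|\::\:\kappa R\le|\xi|<R\}\ge s.
\end{equation}
\end{lem}

\begin{proof}
Taking $\tau=m$ in (\ref{eq:var}) gives
\[
\sum_{|w|=m}p_{w}|\widehat{\varphi_{w}\mu}(\xi_{j})-\hmu(\xi_{j})|^{2}\le s(\kappa^{m}|\xi_{j}|)^{2}-|\hmu(\xi_{j})|^{2}\longrightarrow0.
\]
This proves (1). It also shows that the integral of $e(\xi_{j}X)-\hmu(\xi_{j})$ over any cylinder set tends to $0$. These functions are uniformly bounded, so they tend weakly to $0$ in $L^{2}(\PP)$. Since $e(t_{j}X)\to e(tX)$ in $L^{2}(\PP)$,
\[
\hmu(\xi_{j}+t_{j})-\hmu(\xi_{j})\hmu(t_{j})=\EE\left[(e(\xi_{j}X)-\hmu(\xi_{j}))\,e(t_{j}X)\right]\longrightarrow0,
\]
which proves (2). Finally, the left side of (\ref{eq:var}) is nonnegative. Using this with $\xi=\xi_{j}$ and $\tau=\tau_{R}^{\xi_{j}}$ gives (\ref{eq:shell}).
\end{proof}

\begin{lem}\label{lem:gap}
There are $\delta,\epsilon_{0}\in(0,1)$ such that $|\xi-\xi'|\notin[\kappa\delta,\delta]$ for all $\xi,\xi'\in\Xi(\epsilon_{0})$.
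\end{lem}

\begin{proof}
Choose affinely independent points $x_{0},\dots,x_{d}\in\operatorname{supp}\mu$, and choose $\delta\in(0,1)$ with $\delta|x_{i}-x_{0}|<1$ for all $i$. If $|t|\le\delta$ and $|\hmu(t)|=1$, then each $t(x_{i}-x_{0})$ is an integer of modulus less than $1$, and so $t=0$.

If no $\epsilon_{0}$ works for this $\delta$, then there are extremal sequences $(\xi_{j})$ and $(\xi_{j}')$ with $\xi_{j}'-\xi_{j}\to t$ and $\kappa\delta\le|t|\le\delta$. Lemma \ref{lem:extremal} gives $s=s|\hmu(t)|$, which is impossible.
\end{proof}

A set is called $\delta$-separated if any two of its points are at distance greater than $\delta$.

\begin{lem}\label{lem:count}
There are $\epsilon_{1}\in(0,1)$ and $C_{1}>0$ such that, for every $k\ge1$, a $\delta$-separated subset of $\Xi(\epsilon_{1})\cap\{|\xi|<\kappa^{-k}\}$ has at most $C_{1}k$ elements.
\end{lem}

\begin{proof}
Choose $\epsilon_{1}<\min\{s,\kappa\epsilon_{0}/2\}$ so small that, with $R:=\epsilon_{1}^{-1}$,
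\[
s(\kappa R)^{2}-(s-\epsilon_{1})^{2}\le\epsilon_{0}^{2}/16.
\]
Say that $\xi\in\Xi(\epsilon_{1})$ \emph{survives} if $\xi A_{\omega|m}\in\Xi(\epsilon_{0})$ for all $m\le\tau_{R}^{\xi}$. These frequencies have norm at least $\kappa R\ge\epsilon_{0}^{-1}$. So if $\xi$ does not survive, then $|Y_{m}^{\xi}-\hmu(\xi)|\ge\epsilon_{0}/2$ for some $m\le\tau_{R}^{\xi}$. By Doob's maximal inequality and (\ref{eq:var}), this has probability at most $1/4$.

By (\ref{eq:FK}) there is an integer $L$ with $\PP\{\Vert A_{\omega|Lk}\Vert\le\kappa^{k}\}\ge3/4$ for all $k\ge1$. Let $S$ be a set as in the statement. For each $\xi\in S$, with probability at least $1/2$ the frequency $\xi$ survives and $\tau_{R}^{\xi}\le Lk$. Hence there is a single $\omega$ for which this holds for at least half of the elements of $S$. Fix this $\omega$.

Suppose that $\xi\ne\xi'$ are two such elements with $\tau_{R}^{\xi}=\tau_{R}^{\xi'}=\tau$. The distance $|(\xi-\xi')A_{\omega|m}|$ exceeds $\delta$ at $m=0$, and at each step it is multiplied by at least $\kappa$. By Lemma \ref{lem:gap} it avoids $[\kappa\delta,\delta]$ for $m\le\tau$. So it still exceeds $\delta$ at $m=\tau$.

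Thus $A_{\omega|\tau}$ maps the elements with a given value of $\tau$ to a $\delta$-separated subset of the ball of radius $R$. Their number is therefore bounded in terms of $R/\delta$ and $d$. Since $1\le\tau\le Lk$, the lemma follows.
\end{proof}

\subsection{A subspace of linear growth}

\begin{lem}\label{lem:growth}
There are a nonzero subspace $\V_{0}$ of frequencies, an extremal sequence at bounded distance from $\V_{0}$, and an integer $C_{2}$, such that
\[
\#\{A_{w}|_{\V_{0}}\::\:|w|\le m\}\le C_{2}m\quad\text{for all }m\ge1.
\]
\end{lem}

\begin{proof}
Let $S$ be a maximal $\delta$-separated subset of $\Xi(\epsilon_{1})$. Let $N_{k}$ be the number of its points in the shell $\Sigma_{k}:=\{\kappa^{1-k}\le|\xi|<\kappa^{-k}\}$. We claim that for every $j\ge1$ there is an integer $k_{j}\in(j,2j]$ with
\begin{equation}\label{eq:good}
\sum_{|k-k_{j}|\le m}N_{k}\le9C_{1}(2m+1)\quad\text{for all }0\le m\le j.
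\end{equation}
Otherwise each integer in $(j,2j]$ is the centre of an interval of integers $I\subset[1,3j]$ with $\sum_{k\in I}N_{k}>9C_{1}\#I$. By the Vitali covering lemma, some disjoint subfamily of these intervals has total cardinality at least $j/3$. Then $\sum_{k\le3j}N_{k}>3C_{1}j$, contrary to Lemma \ref{lem:count}.

By (\ref{eq:shell}) there is an extremal sequence with $\xi_{j}\in\Sigma_{k_{j}}$. Let $\V_{0}$ be a subspace of least dimension such that some subsequence stays at bounded distance from it, and restrict $j$ to that subsequence. Clearly $\V_{0}\ne\{0\}$.

If $A_{w}|_{\V_{0}}\ne A_{w'}|_{\V_{0}}$, then $|\xi_{j}A_{w}-\xi_{j}A_{w'}|\to\infty$. Indeed, a subsequence along which this quantity is bounded would stay at bounded distance from the smaller subspace $\{\xi\in\V_{0}:\xi A_{w}=\xi A_{w'}\}$.

Now fix $m$ and let $j$ be large. By Lemma \ref{lem:extremal}, every $\xi_{j}A_{w}$ with $|w|\le m$ lies in $\Xi(\epsilon_{1})$. So it is within $\delta$ of a point of $S$, and that point lies in a shell $\Sigma_{k}$ with $|k-k_{j}|\le m+1$. By the preceding paragraph, words with different restrictions to $\V_{0}$ give different points of $S$. By (\ref{eq:good}) there are at most $9C_{1}(2m+3)$ different restrictions.
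\end{proof}

\subsection{Proof of Proposition \ref{prop:cyclic}}

We shall use Burnside's theorem \cite{Bu}, which states that a subgroup of $GL_{k}(\CC)$ of finite exponent is finite.

\begin{proof}[Proof of Proposition \ref{prop:cyclic}]
Set $O:=\bigcup_{w}\V_{0}A_{w}$, the union being over all words. Finite unions of linear subspaces are algebraic sets, so they satisfy the descending chain condition. They are also closed under finite intersections. Hence there is a smallest such union $Z$ containing $O$. From $OA_{i}\subset O$ we get $Z\subset ZA_{i}^{-1}$. The descending chain $(ZA_{i}^{m})_{m\ge0}$ stabilizes, and so $ZA_{i}=Z$.

Thus $G$ permutes the finitely many maximal subspaces of $Z$. Let $\V$ be one of them which contains $\V_{0}$, and let $G_{\V}$ be its stabilizer, which has finite index in $G$. Fix a word $v_{0}$ such that $\varphi_{v_{0}}\in G_{\V}$ and $B:=A_{v_{0}}$ has norm less than $1$. Put $q:=C_{2}|v_{0}|$.

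\emph{Step 1. For $0\ne\xi\in\V_{0}$, the set $\{\xi A_{w}\}_{w}$ meets at most $q$ orbits of $\langle B\rangle$.} Suppose that $\xi A_{w_{1}},\dots,\xi A_{w_{t}}$ lie in different orbits. Then the $tm$ frequencies $\xi A_{w_{i}}B^{k}$, with $1\le i\le t$ and $1\le k\le m$, are distinct. Lemma \ref{lem:growth} gives $tm\le C_{2}(m|v_{0}|+\max_{i}|w_{i}|)$. Letting $m\to\infty$ yields $t\le q$.

\emph{Step 2. If $\varphi_{w}\in G_{\V}$ then $(A_{w}|_{\V})^{q!}\in\langle B|_{\V}\rangle$.} Write $A=A_{w}$ and let $0\ne\xi\in O$. By Step 1 there are $0\le a<b\le q$ and $m\in\Z$ with
\begin{equation}\label{eq:relation}
\xi A^{b}=\xi A^{a}B^{m}.
\end{equation}
Comparing norms gives $\Vert B\Vert^{|m|}\ge\kappa^{q|w|}$, so $|m|$ is bounded independently of $\xi$. Hence $O$ is covered by finitely many subspaces, each defined by one equation of the form (\ref{eq:relation}). By minimality they also cover $Z$, and so one of them contains $\V$. Since $\V A^{a}=\V$, we obtain $A^{b-a}=B^{m}$ on $\V$. This proves the claim.

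\emph{Step 3. Proof of (1).} Let $\mathbf{G}:=\{A_{g}|_{\V}:g\in G_{\V}\}$, and let $\mathbf{G}^{+}$ be the subsemigroup coming from those $g$ of the form $\varphi_{w}$. By Lemma \ref{lem:index}, $\mathbf{G}$ is generated by $B|_{\V}$ and finitely many elements of $\mathbf{G}^{+}$. After multiplying the latter by powers of $B|_{\V}$, we may assume that they have norm less than $1$. By Step 2, each of them then has a power equal to a nonzero power of $B|_{\V}$, and so commutes with that power. Hence there is $k\ge1$ such that $T:=B^{k}|_{\V}$ is central in $\mathbf{G}$.

By Step 2, each element in the image of $\mathbf{G}^{+}$ in $\mathbf{G}/\langle T\rangle$ has order dividing $Q:=k\cdot q!$. This image is therefore a subgroup. Since it generates, it is the whole quotient. Thus $\gamma^{Q}\in\langle T\rangle$ for all $\gamma\in\mathbf{G}$.

It follows that the homomorphism $\log|\det|$ maps $\mathbf{G}$ into $Q^{-1}\log|\det T|\cdot\Z$, and that its kernel has exponent dividing $Q$. By Burnside's theorem the kernel is finite. So $\langle T\rangle$ has finite index in $\mathbf{G}$. Let $H\subset G_{\V}$ be the preimage of $\langle T\rangle$, and let $v:=v_{0}^{k}$. Then (1) holds.

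\emph{Step 4. Proof of (2).} Let $(\xi_{j})$ be the sequence from Lemma \ref{lem:growth}. For each $m$ the sequence $(\xi_{j}A_{v}^{m})_{j}$ is extremal, and it stays within $C\Vert A_{v}\Vert^{m}$ of $\V$. Choose a term of it in $\Xi(1/m)$ and project that term orthogonally to $\V$. Since $\hmu$ is uniformly continuous, these projections form an extremal sequence as $m\to\infty$.
\end{proof}

\section{The cyclic case}\label{sec:cyclic}

We still assume that $\mu$ is non-Rajchman, and prove the following.

\begin{prop}\label{prop:exists}
There is a P.V. factor $\pi$ such that $\pi\mu$ is non-Rajchman.
\end{prop}

Let $H$, $\V$, $v$ and $T$ be as in Proposition \ref{prop:cyclic}. Define $n:H\to\Z$ by $A_{g}|_{\V}=T^{n(g)}$. Lemma \ref{lem:ladder} applies with $\Theta=|\det T|^{-1}$, and we use the associated notations $\mathcal{R}$, $\lambda$, $I_{j}$, $W_{j}$ and $U_{N}$.

\subsection{Square summability along an orbit}

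The first lemma has a one-dimensional counterpart in \cite{Br}.

\begin{lem}\label{lem:orbit}
There is $0\ne\eta\in\V$ with $|\hmu(\eta T^{-k})|\to s$ as $k\to\infty$.
\end{lem}

\begin{proof}
Take an extremal sequence $(\xi_{j})$ in $\V$, and let $k_{j}\ge0$ be least with $|\xi_{j}T^{k_{j}}|\le1$. Then $k_{j}\to\infty$, and along a subsequence $\eta_{j}:=\xi_{j}T^{k_{j}}$ converges to some $\eta\ne0$.

For $N\ge1$ and $i\ge0$, let $\alpha_{i}^{N}$ be the probability that the first of the numbers $n_{W_{1}}<n_{W_{2}}<\dots$ which is at least $N$ equals $N+i$. By (\ref{eq:renewal}),
\[
\alpha_{i}^{N}=\sum_{m=1}^{N}U_{N-m}\,\PP\{n_{I_{1}}=m+i\}\longrightarrow\alpha_{i}:=\lambda^{-1}\PP\{n_{I_{1}}>i\}.
\]
Since $\sum_{i\ge0}\alpha_{i}=1$, the convergence also holds in $\ell^{1}$. Fix $k$. By (\ref{eq:cut}), for large $j$,
\[
|\hmu(\xi_{j})|\le\sum_{i\ge0}\alpha_{i}^{k_{j}-k}\,|\hmu(\eta_{j}T^{i-k})|.
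\]
Letting $j\to\infty$ gives $s\le\sum_{i\ge0}\alpha_{i}|\hmu(\eta T^{i-k})|$. For each $i$ we have $\limsup_{k}|\hmu(\eta T^{i-k})|\le s$. As $\alpha_{0}>0$, it follows that $\liminf_{k}|\hmu(\eta T^{-k})|\ge s$.
\end{proof}

\begin{lem}\label{lem:l2}
For $g\in H$ put $\Psi_{g}:=\widehat{g\mu}-\hmu$. Then $\sum_{k\in\Z}|\Psi_{g}(\eta T^{k})|^{2}<\infty$.
\end{lem}

\begin{proof}
We have the identity
\begin{equation}\label{eq:cocycle}
\Psi_{gh}(\xi)=\Psi_{g}(\xi)+e(\xi g(0))\,\Psi_{h}(\xi A_{g}).
\end{equation}
It shows that the elements of $H$ for which the sum is finite form a subgroup. By Lemma \ref{lem:ladder} it suffices to treat $g=\varphi_{w}$ with $w\in\mathcal{R}$.

For $\xi\in\V$, the sequence $\widehat{\varphi_{W_{j}}\mu}(\xi)$ is a martingale bounded by $1$. By (\ref{eq:cocycle}) its increments have modulus $|\Psi_{\varphi_{I_{j+1}}}(\xi T^{n_{W_{j}}})|$. The increments are orthogonal, so
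\[
\sum_{N\ge0}U_{N}\sum_{w\in\mathcal{R}}p_{w}|\Psi_{\varphi_{w}}(\xi T^{N})|^{2}\le1.
\]
Take $\xi=\eta T^{-m}$ and let $m\to\infty$. By (\ref{eq:renewal}), the sum in the statement is at most $\lambda/p_{w}$.
\end{proof}

\subsection{Recurrent sequences close to the integers}

Let $\sigma$ be the left shift on the space of real sequences $y=(y_{k})_{k\ge0}$. The next lemma is a form of Pisot's theorem \cite{Pi} which allows multiple roots. We include the classical argument. It uses two facts that can be found in \cite[Chapter I]{Sa2}. By Kronecker's criterion, $\sum m_{k}z^{k}$ is rational if $\det(m_{i+j})_{0\le i,j\le N}=0$ for all large $N$. By Fatou's lemma, a rational power series with integer coefficients has a denominator in $\Z[z]$ with constant term $1$.

\begin{lem}\label{lem:pisot}
Let $\W\ne\{0\}$ be a finite-dimensional $\sigma$-invariant space of real sequences, on which every eigenvalue of $\sigma$ has modulus greater than $1$. Suppose that $\W$ is spanned by
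\[
\W_{0}:=\Bigl\{y\in\W\::\:\sum_{k\ge0}\Vert y_{k}\Vert_{\Z}^{2}<\infty\Bigr\}.
\]
Then there are a hyperbolic matrix $M$ and a linear injection $\iota:\W\to E^{u}$ with $\iota\sigma=M\iota$ and $\iota(\W_{0})\subset\{b^{u}:b\in\Q^{D}\}$.
\end{lem}

\begin{proof}
Let $P$ be the characteristic polynomial of $\sigma|_{\W}$ and let $a:=\deg P$. Take $y\in\W_{0}$, and let $m=(m_{k})$ be a sequence of nearest integers to $y$. Then $\epsilon':=P(\sigma)m$ and $\epsilon'':=P(\sigma)^{2}m$ are square summable.

In the matrix $(m_{i+j})_{0\le i,j\le N}$, apply the unitriangular operations defined by $P$ to the rows and to the columns of index at least $a$. The $(i,j)$ entry becomes $\epsilon'_{i+j-a}$ if exactly one of $i,j$ is at least $a$, and it becomes $\epsilon''_{i+j-2a}$ if both are. So the norm of row $i$ is at most some $c_{i}$ which is independent of $N$, and $c_{i}\to0$. By Hadamard's inequality the determinants tend to $0$. Being integers, they eventually vanish. The two facts above now show that $m$ is annihilated by a monic integer polynomial in $\sigma$. By Gauss's lemma the minimal polynomial $Q_{y}$ of $m$ lies in $\Z[X]$.

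The sequence $m-y$ is linearly recurrent and tends to $0$. So it is annihilated by a polynomial $P_{y}$ with all roots in the open unit disc, and $Q_{y}$ divides $PP_{y}$. An irreducible factor of $Q_{y}$ other than $X$ has no root of modulus $1$, and its constant term is a nonzero integer. It therefore has a root outside the unit circle, which must be a root of $P$. Thus only finitely many such factors occur as $y$ varies, each with multiplicity at most $a$. Consequently there is one monic $Q\in\Z[X]$, with $Q(0)\ne0$ and no root of modulus $1$, such that every $Q_{y}$ divides $X^{t}Q$ for some $t=t(y)$.

The sequence $\sigma^{t}Q(\sigma)y=\sigma^{t}Q(\sigma)(y-m)$ lies in $\W$ and tends to $0$. Since $\sigma$ expands $\W$, we get $Q(\sigma)y=0$. Hence $\W\subset\ker Q(\sigma)$. Identify $\ker Q(\sigma)$ with $\R^{D}$, where $D=\deg Q$, by taking the first $D$ terms. Then $\sigma$ acts as the companion matrix $M$ of $Q$, which is hyperbolic, and $\W\subset E^{u}$. Finally $\sigma^{t}m\in\Z^{D}$ and $\sigma^{t}(m-y)\in E^{s}$, so $y=(M^{-t}\sigma^{t}m)^{u}$.
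\end{proof}

\subsection{Proof of Proposition \ref{prop:exists}}

\begin{proof}[Proof of Proposition \ref{prop:exists}]
Let $x_{0}$ be the fixed point of $\varphi_{v}$. Define an affine map into the space of sequences by
\[
\pi(x):=\bigl(\eta A_{v}^{-k}(x-x_{0})\bigr)_{k\ge0},
\]
and set $\W:=\pi(\R^{d})\ne\{0\}$. We have $\pi\circ\varphi_{v}^{-1}=\sigma\circ\pi$. So $\sigma\W=\W$, and the eigenvalues of $\sigma|_{\W}$ are eigenvalues of $A_{v}^{-1}$, which have modulus greater than $1$. For $g\in H$ the matrices $A_{g}$ and $A_{v}^{n(g)}$ agree on $\V$, and hence
\begin{equation}\label{eq:seq}
\pi(gx)=(\sigma|_{\W})^{-n(g)}\pi(x)+\pi(gx_{0}).
\end{equation}

We claim that $\pi(gx_{0})\in\W_{0}$ for all $g\in H$. Replacing $g$ by $g\varphi_{v}^{-n(g)}$ does not change $gx_{0}$, so we may assume that $n(g)=0$. Then for $\xi\in\V$,
\[
\Psi_{g}(\xi)=\bigl(e(\xi(gx_{0}-x_{0}))-1\bigr)\hmu(\xi).
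\]
Take $\xi=\eta T^{-k}$. Since $|e(t)-1|\ge4\Vert t\Vert_{\Z}$, the claim follows from Lemmata \ref{lem:orbit} and \ref{lem:l2}.

By Lemma \ref{lem:index} the affine span of $Hx_{0}$ is $\R^{d}$, so $\W_{0}$ spans $\W$. Let $M$ and $\iota$ be given by Lemma \ref{lem:pisot}. By (\ref{eq:seq}), the map $\iota\circ\pi$ satisfies (\ref{eq:factor}). Lemma \ref{lem:onto} gives a P.V. factor $\pi'$ with $\V_{\pi'}=\V_{\pi}$. This space contains the extremal sequence $(\eta T^{-k})_{k\ge0}$, so $\pi'\mu$ is non-Rajchman.
\end{proof}

\section{Measures on P.V. factors}\label{sec:measures}

In this section we fix a P.V. factor $\pi$ and $p\in\Delta_{-}$, and write $\nu:=\pi\mu_{p}$. After replacing $M$ by a power we assume that $n:H\to\Z$ is surjective. Lemma \ref{lem:ladder} applies with $\V=\V_{\pi}$ and $\Theta:=|\det(M|_{E^{u}})|$, and we again use the associated notations.

Let $\Gamma$ be the group of maps of $E^{u}$ of the form
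\[
\gamma(y)=M^{-n}(y+z^{u}),\qquad n\in\Z,\ z\in\Q^{D}.
\]
By (\ref{eq:inj}), $\gamma$ determines $n=n(\gamma)$ and $z=z(\gamma)$. We have
\begin{equation}\label{eq:law}
n(\gamma\gamma')=n(\gamma)+n(\gamma'),\qquad z(\gamma\gamma')=M^{n(\gamma')}z(\gamma)+z(\gamma').
\end{equation}
The group $\Gamma$ acts freely, by composition, on the affine surjections $\R^{d}\to E^{u}$. The maps $\pi\circ g$, $g\in G$, lie in finitely many orbits. Choose a set $\mathcal{F}$ of representatives for these orbits with $\pi\in\mathcal{F}$.

For every word $w$ we can write uniquely $\pi\varphi_{w}=\gamma_{w}f_{w}$ with $\gamma_{w}\in\Gamma$ and $f_{w}\in\mathcal{F}$. Put $n_{w}:=n(\gamma_{w})$ and $z_{w}:=z(\gamma_{w})$. If $\varphi_{w}\in H$, then $f_{w}=\pi$ and $n_{w}$ has its previous meaning. The element $\gamma_{w}^{-1}\gamma_{wi}$ depends only on $f_{w}$ and $i$. So by (\ref{eq:law}),
\begin{equation}\label{eq:z}
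|n_{wi}-n_{w}|\le C\quad\text{and}\quad z_{w}=\sum_{k=1}^{|w|}M^{n_{w}-n_{w|k}}z_{w,k},
\end{equation}
where the $z_{w,k}$ belong to a fixed finite subset of $\Q^{D}$.

For $a\ge1$, call $w$ \emph{$a$-regular} if
\[
n_{w}-n_{w|k}\ge a^{-1}(|w|-k)-a\quad\text{for all }0\le k\le|w|.
\]
For such a word the exponents in (\ref{eq:z}) are at least $-a$, and the components of the terms in $E^{s}$ are dominated by a geometric series. So there is an integer $L=L(a)$ with
\begin{equation}\label{eq:regular}
z_{w}\in L^{-1}\Z^{D}\quad\text{and}\quad|z_{w}^{s}|\le L\quad\text{for every }a\text{-regular word }w.
\end{equation}

\subsection{Fourier decay and absolute continuity}

\begin{prop}\label{prop:ac}
If $\nu$ is Rajchman then it has a bounded density. Otherwise it is singular.
\end{prop}

Let $\mathcal{R}_{N}$ be the set of concatenations $w$ of words from $\mathcal{R}$ with $n_{w}=N$. No word in it is a proper prefix of another, and its total weight is $U_{N}$.

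\begin{lem}\label{lem:manyregular}
There is $a\ge1$ such that, for all large $N$, the $a$-regular words of $\mathcal{R}_{N}$ have total weight at least $1/(2\lambda)$.
\end{lem}

\begin{proof}
The words $I_{1}\dots I_{j}$ and $I_{j}\dots I_{1}$ have the same law and the same value of $n$, and the events $\{n_{W_{j}}=N\}$, $j\ge0$, are disjoint. So the words of $\mathcal{R}_{N}$ which are not $a$-regular have total weight at most
\begin{equation}\label{eq:irregular}
\PP\{I_{j}\dots I_{1}\text{ is not }a\text{-regular for some }j\}.
\end{equation}
Let $w=I_{j}\dots I_{1}$, and suppose that the letter in position $k+1$ belongs to the block $I_{i}$. Then
\[
n_{w}-n_{w|k}\ge i-1-C|I_{i}|\quad\text{and}\quad|w|-k\le|I_{1}|+\dots+|I_{i}|.
\]
Since $\EE|I_{1}|<\infty$, almost surely $|I_{i}|=o(i)$ and $|I_{1}|+\dots+|I_{i}|=O(i)$. So almost surely there is one $a$ for which all the words $I_{j}\dots I_{1}$ are $a$-regular. Hence (\ref{eq:irregular}) tends to $0$ as $a\to\infty$, and the lemma follows from (\ref{eq:renewal}).
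\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:ac}]
Suppose that $\nu$ is Rajchman. Take $a$ from Lemma \ref{lem:manyregular} and $L$ from (\ref{eq:regular}). Let $\chi$ be the quotient map from $\R^{D}$ onto the torus $\R^{D}/L^{-1}\Z^{D}$, and let $\mathbf{m}$ be the Haar probability measure of this torus. A nontrivial character of the torus is given by a nonzero integer row $\zeta$. By (\ref{eq:inj}), the restriction of $\zeta M^{N}$ to $E^{u}$ tends to infinity with $N$. Hence $\chi M^{N}\nu\to\mathbf{m}$ weakly.

By (\ref{eq:cut}) we have $\nu\ge\sum_{w\in\mathcal{R}_{N}}p_{w}\cdot\gamma_{w}\nu$. If $w\in\mathcal{R}_{N}$ is $a$-regular and $y\in E^{u}$, then
\[
\chi(M^{N}\gamma_{w}y)=\chi(y+z_{w}^{u})=\chi(y-z_{w}^{s}).
\]
Let $\beta_{N}$ be the measure on $E^{s}$ which places mass $p_{w}$ at $-z_{w}^{s}$ for each such $w$. Identifying $\R^{D}$ with $E^{u}\times E^{s}$, we obtain
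\[
\chi(\nu\times\beta_{N})\le\chi M^{N}\nu.
\]
For large $N$ the measures $\beta_{N}$ have mass in $[1/(2\lambda),1]$, and they are carried by $B^{s}:=\{y\in E^{s}:|y|\le L\}$. Let $\beta\ne0$ be a weak limit point. Then $\chi(\nu\times\beta)\le\mathbf{m}$. So for every compact $F\subset E^{u}$,
\[
\nu(F)\beta(B^{s})\le\mathbf{m}(\chi(F\times B^{s}))\le C\Leb(F).
\]
Thus $\nu$ has a bounded density.

For the second assertion it suffices, by the Riemann--Lebesgue lemma, to show that $\nu$ is either absolutely continuous or singular. We have $\nu=\sum_{w\in\mathcal{R}}p_{w}\cdot\gamma_{w}\nu$. The absolutely continuous part $\nu'$ of $\nu$ satisfies the same relation, so $\nu'=\EE[\gamma_{W_{j}}\nu']$ for every $j$. Almost surely $\gamma_{W_{j}}(y)\to\pi(X)$ for all $y\in E^{u}$. Hence $\nu'$ is a multiple of $\nu$, as required.
\end{proof}

\subsection{A matrix criterion}\label{subsec:matrix}

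Assume now that $\Phi$ is a self-affine IFS. Take a norm for which its maps are contractions, and a closed ball $B$ of that norm with $\varphi_{i}(B)\subset B$ for all $i$. Then $\operatorname{supp}\mu_{p}\subset B$. For an affine surjection $f:\R^{d}\to E^{u}$ put $J(f):=\Leb(f(B))$. Each $\varphi_{i}(B)$ lies in a ball of smaller radius, so there is $\alpha<1$ with
\[
J(f\varphi_{i})\le\alpha J(f),\qquad\text{while}\quad J(\gamma f)=\Theta^{-n(\gamma)}J(f)\text{ for }\gamma\in\Gamma.
\]
In particular $J(\pi\varphi_{w})$ is comparable to $\Theta^{-n_{w}}$. It follows that all words are $a$-regular for a single $a$, and so (\ref{eq:regular}) holds for all words with a single $L$.

For $f\in\Gamma\mathcal{F}$, write $f=\gamma f_{0}$ with $f_{0}\in\mathcal{F}$ and put $n(f):=n(\gamma)$. We define a weighted directed graph. Its vertices are the classes $[f,f']$ of pairs of elements of $\Gamma\mathcal{F}$, where $(f,f')$ is identified with $(\gamma f,\gamma f')$ for $\gamma\in\Gamma$. For each $1\le i\le\ell$ one edge leaves $[f,f']$:
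\begin{itemize}
\item if $J(f)\ge J(f')$, it goes to $[f\varphi_{i},f']$ and has weight $p_{i}\Theta^{n(f\varphi_{i})-n(f)}$;
\item if $J(f)<J(f')$, it goes to $[f,f'\varphi_{i}]$ and has weight $p_{i}$.
\end{itemize}
Let $o:=[\pi,\pi]$. By a \emph{loop} we mean a path from $o$ to $o$. Let $\mathcal{V}$ be the set of vertices which lie on a loop. Let $\mathbf{T}(p)$ be the matrix indexed by $\mathcal{V}$ whose entries are the total weights of the edges from one vertex to another. Note that $\mathcal{V}$ does not depend on $p$, and that $\Theta$ is algebraic.

\begin{lem}\label{lem:graph}
Loops correspond bijectively to pairs of words $(w,w')$ with $\pi\varphi_{w}=\pi\varphi_{w'}\in\Gamma\pi$. The loop of $(w,w')$ has length $|w|+|w'|$ and weight $p_{w}p_{w'}\Theta^{n_{w}}$. The set $\mathcal{V}$ is finite and $\mathbf{T}(p)$ is irreducible.
\end{lem}

\begin{proof}
A path starting at $o$ spells a word $w$ in the first coordinate and a word $w'$ in the second. It is determined by this pair, and it ends at $[\pi\varphi_{w},\pi\varphi_{w'}]$. So it is a loop exactly when $\pi\varphi_{w}=\pi\varphi_{w'}\in\Gamma\pi$. Conversely, every such pair is spelled by a path. Indeed, $J$ strictly decreases with each letter, so when exactly one of the two words has been exhausted the rule selects the other. The length and the weight are as stated. A nonempty word $w$ with $\varphi_{w}\in H$ gives a nontrivial loop $(w,w)$, and irreducibility follows from the definition of $\mathcal{V}$.

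Let $[\pi\varphi_{v},\pi\varphi_{v'}]$ be the vertex reached by an initial segment of the loop $(w,w')$. It equals $[f_{v},\gamma f_{v'}]$ with $\gamma:=\gamma_{v}^{-1}\gamma_{v'}$. Each step decreases the larger of the two values of $J$ by a bounded factor. So their ratio stays bounded, and hence so does $n(\gamma)$. By (\ref{eq:law}) we have $z(\gamma)=z_{v'}-M^{n(\gamma)}z_{v}$. Thus by (\ref{eq:regular}), $z(\gamma)$ has bounded denominators and $z(\gamma)^{s}$ is bounded.

Finally, $\pi\varphi_{v}(B)$ and $\pi\varphi_{v'}(B)$ both contain $\pi\varphi_{w}(B)$. So $f_{v}(B)$ meets $\gamma f_{v'}(B)$, and $z(\gamma)^{u}$ is bounded as well. This leaves finitely many possibilities for $\gamma$.
\end{proof}

\begin{prop}\label{prop:matrix}
For every $p\in\Delta$ we have $\rho(\mathbf{T}(p))\ge1$, with equality if and only if $\pi\mu_{p}$ is absolutely continuous. The set of $p\in\Delta$ for which equality holds is semialgebraic of dimension at most $\ell-2$.
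\end{prop}

\begin{proof}
Write $\rho=\rho(\mathbf{T}(p))$, and let $t_{m}:=(\mathbf{T}(p)^{m})_{oo}$ be the total weight of the loops of length $m$. By Perron--Frobenius theory, $t_{m}\le\rho^{m}$ and $\limsup_{m}t_{m}^{1/m}=\rho$.

For $N\ge0$ let $\mathcal{W}_{N}$ be the set of words with $f_{w}=\pi$ and $n_{w}=N$. The function $J(\pi\varphi_{w})$ is constant on this set, so no word in it is a proper prefix of another. It contains $\mathcal{R}_{N}$. For $\gamma\in\Gamma$ let $P_{N}(\gamma)$ be the sum of $p_{w}$ over $w\in\mathcal{W}_{N}$ with $\gamma_{w}=\gamma$. By (\ref{eq:cut}),
\begin{equation}\label{eq:nuN}
\nu_{N}:=\sum_{\gamma}P_{N}(\gamma)\cdot\gamma\nu\le\nu,\qquad U_{N}\le\sum_{\gamma}P_{N}(\gamma)\le1.
\end{equation}
By Lemma \ref{lem:graph}, the loops with $n_{w}=N$ have total weight
\[
c_{N}:=\Theta^{N}\sum_{\gamma}P_{N}(\gamma)^{2}.
\]
Every loop has $n_{w}\ge0$, since $J$ decreases. By (\ref{eq:z}) and regularity, the loops with $n_{w}=N$ have lengths between $N/C$ and $C(N+1)$.

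Let $\Omega:=\pi(B)$. The sets $\gamma\Omega$ with $P_{N}(\gamma)>0$ lie in $\Omega$ and have measure $\Theta^{-N}\Leb(\Omega)$. Their diameters tend to $0$ as $N\to\infty$. They also have uniformly bounded overlap. Indeed, $y\in\gamma\Omega$ means that $z(\gamma)^{u}\in M^{N}y-\Omega$, and by (\ref{eq:regular}) this confines $z(\gamma)$ to a subset of $L^{-1}\Z^{D}$ of bounded diameter. Therefore the functions
\[
h_{N}:=\sum_{\gamma}P_{N}(\gamma)\frac{1_{\gamma\Omega}}{\Leb(\gamma\Omega)}
\]
satisfy $\Vert h_{N}\Vert_{2}^{2}\le Cc_{N}$. They are supported on $\Omega$ and have integral at least $U_{N}$. By (\ref{eq:renewal}) and the Cauchy--Schwarz inequality, $\liminf c_{N}>0$. Hence $\sum_{m}t_{m}=\sum_{N}c_{N}=\infty$, and $\rho\ge1$.

Suppose that $\nu$ is absolutely continuous. By Proposition \ref{prop:ac} its density is bounded. Then (\ref{eq:nuN}) gives $P_{N}(\gamma)\le\nu(\gamma\Omega)\le C\Theta^{-N}$ whenever $P_{N}(\gamma)>0$, and so $c_{N}\le C$. Thus $t_{m}=O(m)$ and $\rho=1$.

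Suppose conversely that $\rho=1$. Then $t_{m}\le1$ for all $m$, so $\sum_{N\le N_{0}}c_{N}=O(N_{0})$. Hence $c_{N}$ is bounded along some sequence $N\to\infty$. Along a subsequence $h_{N}$ converges weakly in $L^{2}(\Omega)$ to some $h\ge0$ with $\int h\ge\lambda^{-1}$. Since the diameters of the sets $\gamma\Omega$ tend to $0$, the measures $\nu_{N}$ converge weakly to $h\,dy$ along this subsequence. So $\nu\ge h\,dy$, and $\nu$ is not singular. By Proposition \ref{prop:ac} it is absolutely continuous.

The set $\{p\in\Delta:\rho(\mathbf{T}(p))=1\}$ is semialgebraic by the Tarski--Seidenberg theorem. Since $\rho(\mathbf{T}(p))$ is a simple eigenvalue, it is a real analytic function on the connected manifold $\Delta$. Choose $k\ge1$ with $\varphi_{1}^{k}\in H$. The loop $(1^{k},1^{k})$ has weight at least $p_{1}^{2k}\Theta$, which exceeds $1$ when $p_{1}$ is close to $1$. So this function is not identically $1$. The set therefore has empty interior in $\Delta$, and its dimension is at most $\ell-2$.
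\end{proof}

\section{Proof of the main results}\label{sec:proof}

Let $\pi_{1},\dots,\pi_{r}$ be the factors given by Lemma \ref{lem:finite}.

\begin{proof}[Proof of Theorem \ref{thm:A}]
If $\mu_{p}$ is Rajchman, then so is its image under every affine surjection. Thus (1) implies (2) by Proposition \ref{prop:ac}. Clearly (2) implies (3).

Suppose that (1) fails. By Proposition \ref{prop:exists} there is a P.V. factor $\pi$ such that $\widehat{\mu_{p}}$ does not tend to $0$ along $\V_{\pi}$. Choose $j$ with $\V_{\pi}\subset\V_{\pi_{j}}$. Then $\pi_{j}\mu_{p}$ is non-Rajchman, and by Proposition \ref{prop:ac} it is singular. So (3) fails.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Condition (2) implies (1), since $\Delta$ has dimension $\ell-1$. Condition (1) implies (3) by Proposition \ref{prop:exists}. If (3) holds, then by Propositions \ref{prop:ac} and \ref{prop:matrix} the image of $\mu_{p}$ under the factor is non-Rajchman for all $p$ outside a semialgebraic set of dimension at most $\ell-2$. This gives (2). Conditions (3) and (4) are equivalent by Lemma \ref{lem:tuple}.

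Finally, let $\mathbf{T}_{j}(p)$ be the matrix associated with $\pi_{j}$ in Section \ref{subsec:matrix}. By Theorem \ref{thm:A}, $\mu_{p}$ is Rajchman if and only if every $\pi_{j}\mu_{p}$ is absolutely continuous. By Proposition \ref{prop:matrix}, this holds if and only if $\rho(\mathbf{T}_{j}(p))=1$ for all $j$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Br}
J.~Br\'emont.
\newblock Self-similar measures and the Rajchman property.
\newblock {\em Ann. H. Lebesgue}, 4:973--1004, 2021.

\bibitem{BM}
G.~Brown and W.~Moran.
\newblock Bernoulli measure algebras.
\newblock {\em Acta Math.}, 132:77--109, 1974.

\bibitem{Bu}
W.~Burnside.
\newblock On criteria for the finiteness of the order of a group of linear substitutions.
\newblock {\em Proc. London Math. Soc. (2)}, 3:435--440, 1905.

\bibitem{Er}
P.~Erd\H{o}s.
\newblock On a family of symmetric Bernoulli convolutions.
\newblock {\em Amer. J. Math.}, 61(4):974--976, 1939.

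\bibitem{EFP}
P.~Erd\H{o}s, W.~Feller, and H.~Pollard.
\newblock A property of power series with positive coefficients.
\newblock {\em Bull. Amer. Math. Soc.}, 55:201--204, 1949.

\bibitem{Fe}
W.~Feller.
\newblock {\em An introduction to probability theory and its applications}, volume II.
\newblock Wiley, second edition, 1971.

\bibitem{FY}
D.-J. Feng and T.-H. Yi.
\newblock On the Rajchman property of homogeneous self-affine measures, 2026.
\newblock arXiv:2609.23474.

\bibitem{FK}
H.~Furstenberg and H.~Kesten.
\newblock Products of random matrices.
\newblock {\em Ann. Math. Statist.}, 31:457--469, 1960.

\bibitem{LNR}
K.-S. Lau, S.-M. Ngai, and H.~Rao.
\newblock Iterated function systems with overlaps and self-similar measures.
\newblock {\em J. London Math. Soc. (2)}, 63(1):99--116, 2001.

\bibitem{LS2}
J.~Li and T.~Sahlsten.
\newblock Fourier transform of self-affine measures.
\newblock {\em Adv. Math.}, 374:107349, 2020.

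\bibitem{LS}
J.~Li and T.~Sahlsten.
\newblock Trigonometric series and self-similar sets.
\newblock {\em J. Eur. Math. Soc.}, 24(1):341--368, 2022.

\bibitem{Ly}
R.~Lyons.
\newblock Seventy years of Rajchman measures.
\newblock {\em J. Fourier Anal. Appl.}, Kahane Special Issue, 363--377, 1995.

\bibitem{Pi}
C.~Pisot.
\newblock La r\'epartition modulo 1 et les nombres alg\'ebriques.
\newblock {\em Ann. Scuola Norm. Super. Pisa Cl. Sci.}, 7(3-4):205--248, 1938.

\bibitem{Ra}
A.~Rapaport.
\newblock On the Rajchman property for self-similar measures on $\mathbb{R}^{d}$.
\newblock {\em Adv. Math.}, 403:108375, 2022. arXiv:2104.03955.

\bibitem{Sah}
T.~Sahlsten.
\newblock Fourier transforms and iterated function systems, 2023.
\newblock arXiv:2311.00585.

\bibitem{Sa}
R.~Salem.
\newblock Sets of uniqueness and sets of multiplicity.
\newblock {\em Trans. Amer. Math. Soc.}, 54(2):218--228, 1943.

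\bibitem{Sa2}
R.~Salem.
\newblock {\em Algebraic numbers and Fourier analysis}.
\newblock D. C. Heath, Boston, 1963.

\bibitem{So}
B.~Solomyak.
\newblock Fourier decay for homogeneous self-affine measures.
\newblock {\em J. Fractal Geom.}, 9:193--206, 2022.

\bibitem{VY}
P.~P. Varj\'u and H.~Yu.
\newblock Fourier decay of self-similar measures and self-similar sets of uniqueness.
\newblock {\em Anal. PDE}, 15(3):843--858, 2022.

\end{thebibliography}

\end{document}
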